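\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sinc}{sinc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Kloosterman Sum Zeta Functions\\ in the Vinogradov--Korobov Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Kloosterman sums $S(m,n,c)$ of an arbitrary cofinite Fuchsian group with a cusp and an arbitrary multiplier system. When $T=2+|m|+|n|+|t|$ is large, we find cancellation in
$$\sum_{c\le X}S(m,n,c)\,c^{-it}$$
as soon as $\log X$ is large compared with $(\log T)^{2/3}$, whatever the signs of $m$ and $n$. It follows that Selberg's Kloosterman sum zeta function is $O(T^{B(1-\sigma)^{3/2}}(\log T)^{2/3})$ at $\sigma+it$. This has the shape of the Vinogradov--Korobov bound for $\zeta(s)$, and it breaks the convexity bound coming from the work of Goldfeld and Sarnak. The main tool is a form of Vinogradov's method that uses no integrality. We also obtain cancellation beyond the square-root bound in sums of opposite sign Sali\'e sums with a very large argument.
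\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=\SL(2,\R)$ and let $U$ be the group generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Let $\Gamma\subset G$ be a cofinite discrete subgroup in which the stabilizer of $\infty$ is $\Gamma_\infty=\pm U$. Let $\chi$ be a multiplier system of real weight $\kappa$. This means that $|\chi|=1$ and that
\[
J(\gamma,z)=\chi(\gamma)e^{i\kappa\arg(cz+d)},\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix},
\]
satisfies $J(\gamma\gamma',z)=J(\gamma,\gamma'z)J(\gamma',z)$ and $J(-I,z)=1$. Write $e(x)=e^{2\pi ix}$ and $\chi\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=e(\alpha)$. For $m,n\in\alpha+\Z$, the Kloosterman sum and Selberg's zeta function \cite{Sel} are
\[
S(m,n,c)=\sum_{\substack{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)=\gamma\in\Gamma\\ 0\le a,d<c}}\overline{\chi}(\gamma)\,e\Big(\frac{ma+nd}{c}\Big),\qquad
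Z_{m,n}(s)=\sum_{c>0}\frac{S(m,n,c)}{c^{2s}}.
\]
The sums with $c\le X$ contain $O(X^2)$ terms in all, so the series converges absolutely for $s=\sigma+it$ with $\sigma>1$. In this generality there is no substitute for Weil's bound.

The problem of Linnik and Selberg is to find cancellation as $c$ varies, or equivalently to bound $Z_{m,n}(s)$, uniformly in the parameters. The usual approach is spectral. For fixed positive $m,n$, Goldfeld and Sarnak \cite{GS} obtained $Z_{m,n}(s)\ll|t|^{1/2}$ for $\sigma>\frac12$; see also \cite{Hej,Pri}, and see \cite{Good} for the partial sums. The Phragm\'en--Lindel\"of principle turns this into the convexity bound
\begin{equation}\label{eq:convexity}
Z_{m,n}(s)\ll|t|^{1-\sigma+\vep},\qquad \tfrac12<\sigma\le1.
\end{equation}
For the modular group, Kuznetsov's estimate \cite{Kuz} was made uniform in $m,n$ by Sarnak and Tsimerman \cite{ST} when $mn>0$, and by K\i ral \cite{Kir} when $mn<0$. These spectral bounds detect cancellation only when $X$ exceeds a fixed power of $|mn|$ and $|t|$.

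Our main result removes this restriction, with cancellation measured against the trivial bound $X^2$. Throughout we put
\[
T=2+|m|+|n|+|t|,\qquad \mathcal E(X,T)=T^{-\delta}+\exp\Big(-\delta\,\frac{(\log X)^3}{(\log T)^2}\Big),
\]
where $\delta>0$ is a sufficiently small absolute constant.

\begin{theorem}\label{thm:sums}
For all $m,n\in\alpha+\Z$, $t\in\R$ and $X\ge2$,
\[
\sum_{c\le X}S(m,n,c)\,c^{-it}\ll X^2\,\mathcal E(X,T).
\]
The implied constant depends only on the covolume of $\Gamma$.
\end{theorem}

Thus we save a power of $X$ throughout the range $X\le T\le X^A$, for every $A$. The sum is $o(X^2)$ whenever $T\to\infty$ and $\log X/(\log T)^{2/3}\to\infty$. Some condition of this kind is necessary. If $\chi=1$ and $n=t=0$, Dirichlet's approximation theorem gives a positive integer $m\le\exp(O(X^2))$ for which there is no cancellation.

\begin{theorem}\label{thm:zeta}
There is an absolute constant $B$ such that, for all $m,n\in\alpha+\Z$, $\frac34\le\sigma\le1$ and $|t|\ge\log T$,
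\[
Z_{m,n}(\sigma+it)\ll_{\Gamma,\kappa} T^{B(1-\sigma)^{3/2}}(\log T)^{2/3}.
\]
\end{theorem}

Interpolating between this and the Goldfeld--Sarnak estimate lowers the exponent in \eqref{eq:convexity} for every $\frac12<\sigma<1$. For the modular group $Z_{0,0}(s)=\zeta(2s-1)/\zeta(2s)$. The exponents $\frac32$ and $\frac23$ are those in the bound of Vinogradov, Korobov and Richert for $\zeta(s)$; see \cite[\S8.5]{IK}.

The same proof applies with one of the two cusps replaced by an interior point.

\begin{theorem}\label{thm:orbit}
Fix $z\in\HH$ and put $c(\gamma)=(\Im\gamma z)^{-1/2}$. For $m\in\Z$, $t\in\R$ and $X\ge2$,
\[
\sum_{\substack{\gamma\in U\backslash\Gamma\\ c(\gamma)\le X}}e(m\Re\gamma z)\,c(\gamma)^{-it}\ll_{\Gamma,z}X^2\,\mathcal E(X,2+|m|+|t|).
\]
\end{theorem}

\begin{cor}\label{cor:salie}
Fix an integer $D\ge1$. For all $h\in\Z$ and $X\ge2$,
\[
\sum_{c\le X}\ \sum_{\substack{b\bmod c\\ b^2\equiv-D\bmod c}}e\Big(\frac{hb}{c}\Big)\ll_D X\,\mathcal E(X,2+|h|).
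\]
Let $\epsilon_c=1$ or $i$ according as $c\equiv1$ or $3\bmod4$. Then for every prime $\ell>X$,
\[
\sum_{\substack{c\le X\\ c\text{ odd}}}\frac{1}{\epsilon_c\sqrt c}\sum_{d\bmod c}\Big(\frac dc\Big)e\Big(\frac{d-D\ell^2\overline d}{c}\Big)\ll_D X\exp\Big(-\delta\frac{(\log X)^3}{(\log\ell)^2}\Big).
\]
\end{cor}

We should say what is not proved. For the classical Kloosterman sums with fixed $mn\neq0$, Weil's bound is stronger than Theorems \ref{thm:sums} and \ref{thm:zeta}, and we do not improve Kuznetsov's exponent $\frac16$. Those two theorems are of interest for non-arithmetic and noncongruence groups and for general multipliers. In Corollary \ref{cor:salie}, on the other hand, the saving comes on top of square-root cancellation in each complete sum.

The proof begins by cutting a matrix of $\Gamma$ into two factors, which produces a bilinear form. This device is familiar from the work of Bourgain and Kontorovich \cite{BK} and Bourgain and Dyatlov \cite{BD}. We then follow the outline of Vinogradov's method: Taylor expansion, two applications of H\"older's inequality, and a mean value theorem. The classical method discards the huge Taylor coefficients of low degree by periodicity, which is possible only because the variables are integers. Our variables are real numbers about which we know only upper bounds for their density. We therefore pay for these coefficients in the mean value theorem, and arrange the factorization so that the coefficients of higher degree more than repay the loss.

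The mean value estimate is in Section \ref{sec:mean}. Its induction is modelled on Vinogradov's and is organized by the broad--narrow dichotomy of Bourgain and Guth \cite{BG}. A mean value theorem for separated real points, over a much larger cube, is in \cite{BDG}. Section \ref{sec:bilinear} contains the bilinear estimate. The three theorems are proved in Sections \ref{sec:factor}, \ref{sec:growth} and \ref{sec:salie}.

\section{A Mean Value Estimate for Real Points}\label{sec:mean}

In this section and the next, $k\ge10^5$ is a multiple of $100$, and
\begin{equation}\label{eq:parameters}
R\ge e^{k^3},\qquad \rho=R^{-2/k},\qquad N=\lceil R^{50/k}\rceil.
\end{equation}
A \emph{node} is a pair $(w,\mu)$ with $0\le\Re w<1$, $|\Im w|\le1/N$ and $0\le\mu<1$. Non-real $w$ are needed only for Theorem \ref{thm:orbit}. To a node we attach the vector
\[
\p(w,\mu)=\Re\,(w,w^2,\dots,w^k,\ \mu,\mu w,\dots,\mu w^{k-1})\in\R^{2k}.
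\]
A finitely supported complex measure $\lambda$ on the nodes is \emph{regular} if, for every axis-parallel rectangle with both sides at least $1/N$, the nodes with $(\Re w,\mu)$ in the rectangle have $|\lambda|$-mass at most its area. In particular the total mass is at most $1$.

Let $\sinc x=\sin(\pi x)/(\pi x)$ and $\Omega(\beta)=\prod_{i\le2k}\sinc^2(\beta_i/R)$. Then $\int\Omega=R^{2k}$, and $\widehat\Omega$ is supported in $[-1/R,1/R]^{2k}$.

\begin{prop}\label{prop:mean}
If $\lambda$ is regular and $q=1001k^2$, then
\[
\int_{\R^{2k}}\Big|\int e(\beta\cdot\p)\,d\lambda\Big|^{2q}\Omega(\beta)\,d\beta\le R^{0.11k}.
\]
\end{prop}

\begin{proof}
Put $H=\lfloor R^{1/(40k^2)}\rfloor$ and $Q=H^{1000}$. By \eqref{eq:parameters},
\[
H\ge\max(16k^2,2^{100}),\qquad \log Q\ge\frac{20\log R}{k^2},\qquad Q^{2k}\le N.
\]
For a half-open interval $I\subset[0,1)$ of length $|I|\ge1/N$ let
\[
f_I(\beta)=\frac1{|I|}\int_{\Re w\in I}e(\beta\cdot\p)\,d\lambda,
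\]
so that $|f_I|\le1$. For $0\le l\le k$ let $K_l(r)=\sup_{|I|=Q^{-l}}\int|f_I|^{2r}\Omega$. Finally put
\[
\vartheta_{l,j}=\frac{\max(Q^{-(l+1)j},R^{-1})}{\max(Q^{-lj},R^{-1})},\qquad \Theta_l=\prod_{j=1}^k\vartheta_{l,j}\vartheta_{l,j-1}.
\]
Note that $\vartheta_{l,j}=\min\big(1,\max(Q^{-j},Q^{lj}/R)\big)\ge Q^{-j}$, so $\Theta_l\ge Q^{-k^2}$. We claim that
\begin{equation}\label{eq:step}
K_l(r+k)\le H^{2k^2}\Theta_l\,K_{l+1}(r)
\end{equation}
for integers $0\le l<k$ and $1000k^2\le r\le q$.

Let $|I|=Q^{-l}$. Divide $I$ into $H$ equal intervals $I_h$, and also into $Q$ equal intervals $I'$. Both $|f_I|$ and $|f_{I_h}|$ are at most $\max_{I'}|f_{I'}|$. For a given $\beta$, call $h$ large if $|f_{I_h}|\ge\frac12|f_I|$. Since $f_I$ is the mean of the $f_{I_h}$, we have $\frac12|f_I|\le H^{-1}\sum_{h\text{ large}}|f_{I_h}|$. If fewer than $2k$ indices are large, then $|f_I|\le(4k/H)\max|f_{I'}|$. Otherwise there are $k$ large indices, no two of them adjacent. In either case
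\begin{equation}\label{eq:broad}
|f_I|^{2r+2k}\le\Big((4k/H)^{2r}+4^k\sum_{h_1,\dots,h_k}\prod_{i=1}^k|f_{I_{h_i}}|^2\Big)\sum_{I'}|f_{I'}|^{2r},
\end{equation}
where the sum is over tuples with $h_{i+1}\ge h_i+2$. Here $(4k/H)^{2r}\le H^{-r}\le\Theta_l$.

Fix such a tuple and an interval $I'$, and let $x_0$ be the left endpoint of $I'$. In
\begin{equation}\label{eq:multilinear}
\int\prod_{i=1}^k|f_{I_{h_i}}|^2\,|f_{I'}|^{2r}\,\Omega
\end{equation}
expand the product as a sum over nodes $(w_i,\mu_i)$, $(w_i',\mu_i')$ with real parts in $I_{h_i}$. The integral attached to one choice of nodes is at most $K_{l+1}(r)$ in absolute value. It vanishes unless $\sum_i(\p(w_i,\mu_i)-\p(w_i',\mu_i'))$ is within $1/R$, in each coordinate, of a sum of $r$ differences of vectors $\p(w,\mu)$ with $\Re w\in I'$.

These last nodes satisfy $|w-x_0|\le2Q^{-l-1}$. Put $\tau_i=Q^l(w_i-x_0)$ and $\tau_i'=Q^l(w_i'-x_0)$. By the binomial theorem, the quantities
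\[
\Re\sum_i(\tau_i^j-\tau_i'^{\,j})\quad(1\le j\le k),\qquad \Re\sum_i(\mu_i\tau_i^j-\mu_i'\tau_i'^{\,j})\quad(0\le j<k)
\]
are then bounded by $2r(2/Q)^j+2^jQ^{lj}/R$. They are also trivially bounded by $2k\cdot2^j$, and hence by $3^k\vartheta_{l,j}$.

Fix the primed nodes. We measure the unprimed nodes satisfying these inequalities with $\prod_i|\lambda|/|I_{h_i}|$. In the coordinates $(\xi_i,\mu_i)=(\Re\tau_i,\mu_i)$, cut their range into cubes of side $Q^{-k}$. As $Q^{-l-k}\ge1/N$, regularity shows that each cube has mass at most $H^k$ times its volume. Since $|\Im\tau_i|\le Q^{-k}$, the map
\[
(\xi_i,\mu_i)_{i\le k}\longmapsto\Big(\sum_i\xi_i^j,\ \sum_i\mu_i\xi_i^{j-1}\Big)_{1\le j\le k}
\]
sends every cube containing a solution into one fixed box, with sides $4^k\vartheta_{l,j}$ and $4^k\vartheta_{l,j-1}$. The $\xi_i$ lie in disjoint intervals, so this map is injective by Newton's identities and Vandermonde's determinant. Its Jacobian is
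\[
k!\prod_{i<i'}(\xi_i-\xi_{i'})^2\ge H^{-k(k-1)}.
\]
The mass in question is therefore at most $(16H)^{k^2}\Theta_l$. The primed nodes have total mass at most $1$, so \eqref{eq:multilinear} is at most $(16H)^{k^2}\Theta_lK_{l+1}(r)$. Now \eqref{eq:step} follows from \eqref{eq:broad}, because $Q\big(1+(4H)^k(16H)^{k^2}\big)\le H^{2k^2}$.

Apply \eqref{eq:step} for $l=0,\dots,k-1$ and use $K_k(1000k^2)\le R^{2k}$. The product of the $\vartheta_{l,j}$ over $l$ telescopes, and we get
\begin{align*}
K_0(q)&\le H^{2k^3}R\prod_{j\ge1}\max(1,RQ^{-kj})^2\le H^{2k^3}R\exp\Big(\frac{(\log R)^2}{k\log Q}\Big)\\
&\le R^{k/20+1+k/20}\le R^{0.11k}.\qedhere
\end{align*}
\end{proof}

\section{Bilinear Forms}\label{sec:bilinear}

For real $A_1,A_2,A_3$, a node $(x,\mu)$ with $x$ real, and a node $(w,\nu)$, put
\begin{equation}\label{eq:phase}
\Phi=\Re\Big(\frac{A_1\mu w+A_2\nu x}{1-\rho xw}+A_3\log(1-\rho xw)\Big).
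\end{equation}

\begin{prop}\label{prop:bilinear}
Suppose that $R^{0.99}\le\max|A_i|\le R$. Let $\lambda_1,\lambda_2$ be regular, with $\lambda_1$ supported on real nodes. Then
\[
\iint e(\Phi)\,d\lambda_1\,d\lambda_2\ll R^{-10^{-9}/k^3},
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
We have
\[
\Phi=\sum_{j\ge1}\rho^{j-1}\Big(A_1\,\mu x^{j-1}\Re w^j+A_2\,x^j\,\nu\Re w^{j-1}-\frac{A_3\rho}{j}\,x^j\Re w^j\Big).
\]
The terms with $j>k$ contribute $O(R(2\rho)^k)=O(R^{-1/2})$, and we drop them. What remains is $\p(x,\mu)\cdot M\p(w,\nu)$, where $M$ is a direct sum of $k$ blocks of size $2\times2$. Let $I_0$ be the corresponding double integral.

Let $m_1,\dots,m_{2k}\le3R$ be the singular values of $M$. Put $m_i^*=\max(1,m_i)$ and $\Pi=\prod m_i^*$. The $j$th block has an entry, and hence a singular value, of size at least $R^{0.99}\rho^j/j$. Since $k!\le R$,
\begin{equation}\label{eq:gain}
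\Pi\ge\prod_{j\le0.49k}\frac{R^{0.99-2j/k}}{j}\ge R^{0.245k-2}\ge R^{0.24k}.
\end{equation}

Regard $\lambda_1,\lambda_2$ as measures on $\R^{2k}$ by means of $\p$. H\"older's inequality gives
\[
|I_0|^q\le\iint e(\mathbf u\cdot M\mathbf v)\,d\lambda_1'(\mathbf u)\,d\lambda_2^{*q}(\mathbf v)
\]
for some $\lambda_1'$ with $|\lambda_1'|\le|\lambda_1|$. A second application, in the other variable, gives
\[
|I_0|^{q^2}\le I_1:=\iint e(\mathbf u\cdot M\mathbf v)\,d\Lambda_1(\mathbf u)\,d\Lambda_2(\mathbf v),\qquad|\Lambda_a|\le|\lambda_a|^{*q}.
\]
The measures $|\lambda_a|^{*q}$ are supported in the ball of radius $S=3^k$.

Choose orthonormal coordinates for $\mathbf u$ and for $\mathbf v$ in which the phase is $\sum m_iu_iv_i$. The double large sieve \cite[Lemma 2.4]{BI} states that for points of $\R^d$ with $|x_i|\le X_i$ and $|y_i|\le Y_i$,
\[
\Big|\sum_{\mathbf x,\mathbf y}a_{\mathbf x}b_{\mathbf y}e(\mathbf x\cdot\mathbf y)\Big|^2\le\prod_{i\le d}2\pi^2(1+X_iY_i)\sum_{|x_i-x_i'|\le\frac1{2Y_i}}|a_{\mathbf x}a_{\mathbf x'}|\sum_{|y_i-y_i'|\le\frac1{2X_i}}|b_{\mathbf y}b_{\mathbf y'}|.
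\]
Taking $x_i=m_iu_i$, $y_i=v_i$, $X_i=Sm_i^*$ and $Y_i=S$, we obtain
\[
I_1^2\le(4\pi^2S^2)^{2k}\,\Pi\,\mathcal N_1\mathcal N_2.
\]
Here $\mathcal N_a$ is the $|\lambda_a|^{*q}\times|\lambda_a|^{*q}$-mass of the pairs whose difference $\mathbf z$ satisfies $|z_i|\le2S/m_i^*$ for all $i$.

Put $b_i=m_i^*/(8S)$. On these pairs $\prod\sinc^2(b_iz_i)\ge2^{-2k}$. The Fourier transform of this product is bounded by $\prod b_i^{-1}$. It is supported in the ball of radius $R/4$, where $\Omega\ge2^{-2k}$. Proposition \ref{prop:mean}, applied to $|\lambda_a|$, therefore gives
\[
\mathcal N_a\le(32S)^{2k}\,\Pi^{-1}R^{0.11k}.
\]
Together with \eqref{eq:gain} this yields
\[
|I_0|^{2q^2}\le e^{10k^2}R^{0.22k}\,\Pi^{-1}\le R^{-k/100}.
\]
Since $200q^2\le10^9k^4$, the proposition follows.
\end{proof}

\section{Expressing Sums of Kloosterman Sums as Bilinear Forms}\label{sec:factor}

Write $v(h)$ for the bottom row of $h\in G$. The set $\mathcal O=v(\Gamma)$ is in bijection with $U\backslash\Gamma$. The lower left entry of $\gamma\gamma'^{-1}$ is $\det(v(\gamma),v(\gamma'))$, so Shimizu's lemma gives
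\begin{equation}\label{eq:shimizu}
|\det(u,u')|\ge1\qquad(u,u'\in\mathcal O,\ u'\ne\pm u).
\end{equation}
Hence the fractions $d/c$ with $0<c\le X$ are $X^{-2}$-spaced, and there are at most $X^2+1$ double cosets in $U\backslash\Gamma/U$ with $0<c\le X$.

Write $h=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)h_v$, where $h_v$ is a chosen matrix with bottom row $v$. Then $dh=d\xi\,dv$ is a Haar measure on $G$, and
\begin{equation}\label{eq:line}
v(\gamma h)=v(\gamma h_v)+c\,\xi\,v.
\end{equation}
Let $F$ be a function on $U\backslash\Gamma/U$ supported on $c>0$, and let $\phi$ be bounded with compact support. Unfolding gives
\begin{equation}\label{eq:unfold}
\begin{split}
\int_{\Gamma\backslash G}\ \sum_{\gamma_1,\gamma_2\in U\backslash\Gamma}&\phi\big(v(\gamma_1g),v(\gamma_2g)\big)F(\gamma_1\gamma_2^{-1})\,dg\\
&=\sum_{\gamma\in U\backslash\Gamma/U}F(\gamma)\int_G\phi\big(v(\gamma h),v(h)\big)\,dh.
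\end{split}
\end{equation}
We first use this to show that $\mathcal Og$ is well spaced for most $g$.

\begin{lemma}\label{lem:spacing}
Let $N\ge1$ be an integer, let $Y\ge N^2$ and $L\ge1$, and let $h_0$ be a real matrix of determinant $\pm1$. Put
\[
\mathcal P(g)=\big\{(x,\mu)\in[0,1)\times[\tfrac1{32},1):\ \sqrt{Y/\mu}\,(1,x)h_0\in\mathcal Og\big\}.
\]
Divide $[0,1)^2$ into squares of side $1/N$. Call a point of $\mathcal P(g)$ heavy if its square contains more than $LY/N^2$ points of $\mathcal P(g)$, and light otherwise. Then $\#\mathcal P(g)\ll Y$ for every $g$, and
\[
\int_{\Gamma\backslash G}\#\{\text{heavy points of }\mathcal P(g)\}\,dg\ll Y/L.
\]
\end{lemma}

\begin{proof}
The vectors attached to two distinct points have determinant of absolute value
\[
c=\frac{Y|x-x'|}{\sqrt{\mu\mu'}}\le32Y|x-x'|,
\]
and $c\ge1$ by \eqref{eq:shimizu}. This proves the first claim.

For the second it is enough to show that the number of ordered pairs in a common square has integral $O(Y^2/N^2)$. The vectors lie in a region of area $O(Y)$, so the diagonal pairs contribute $O(Y)$. To the other pairs, ordered so that the determinant is positive, we apply \eqref{eq:unfold}. Only double cosets with $c\le32Y/N$ occur.

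After multiplication by $h_0^{-1}$, the two vectors have first coordinates which are at least $\sqrt Y$ and differ by $O(\sqrt Y/N)$. By \eqref{eq:line} this confines $\xi$ to an interval of length $O(1/(cN))$. Each double coset thus contributes $O(Y/(cN))$, and the total is $O(Y^2/N^2)$.
\end{proof}

A rectangle with sides at least $1/N$ and area $A$ meets at most $9AN^2$ squares. So any measure which gives each light point a mass of modulus at most $1/(9LY)$, and has no other mass, is regular.

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Let $k$ be the least multiple of $100$ with
\[
k\ge\max(10^5,\ 400\log T/\log X),
\]
and put $\eta=T^{-10^{-9}/k^3}$. Since $\eta^{1/7}\le\mathcal E(X,T)$, it suffices to prove the bound $O(X^2\eta^{1/7})$. This is trivial if $T<e^{k^3}$. So we may take $R=T$ in \eqref{eq:parameters}.

The terms with $c\le\sqrt X$ contribute $O(X)$, which is acceptable. Splitting the rest dyadically and renaming $X$, we are left with showing that
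\begin{equation}\label{eq:dyadic}
\mathcal S:=\sum_{X/2<c\le X}S(m,n,c)c^{-it}\ll X^2\eta^{1/7}\qquad\text{for }X\ge T^{200/k}.
\end{equation}

Choose $Y_1,Y_2$ with $Y_1Y_2=\rho X^2/16$, taking $Y_1=N^2$ if $|m|\ge|n|$ and $Y_2=N^2$ otherwise. The lower bound on $X$ ensures that both are at least $N^2$. Let $\phi(u,v)$ be the indicator function of the pairs
\[
u=r_1(1,x),\quad v=r_2(\rho y,1),\qquad r_1=\sqrt{Y_1/\mu},\quad r_2=\sqrt{Y_2/(\rho\nu)},
\]
with $x,y\in[0,1)$, $\mu\in[\frac1{32},1)$ and $\nu\in[\frac12,1)$. Their determinant is
\begin{equation}\label{eq:c}
c=r_1r_2(1-\rho xy)=\frac{X(1-\rho xy)}{4\sqrt{\mu\nu}}.
\end{equation}
Apply \eqref{eq:unfold} with $F(\gamma)=\overline\chi(\gamma)e((ma+nd)/c)c^{-it}$ for $X/2<c\le X$, and $F=0$ otherwise. For such $c$ the condition on $\mu$ holds automatically, by \eqref{eq:c}. From \eqref{eq:line} we get $r_1^2\,dx=\det(u,du)=c^2\,d\xi$, while $dv=\rho r_2\,dr_2\,dy$. Therefore
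\[
\int_G\phi\big(v(\gamma h),v(h)\big)\,dh=W:=\frac{\log2}{2}\int_0^1\!\!\int_0^1\frac{\rho\,dx\,dy}{(1-\rho xy)^2}\asymp\rho,
\]
independently of $\gamma$. So $W\mathcal S=\int_{\Gamma\backslash G}\mathcal B(g)\,dg$, where $\mathcal B(g)$ is the double sum on the left of \eqref{eq:unfold}.

Next we separate the variables in $\mathcal B(g)$. Fix coset representatives, and write $\gamma_ig=\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)$ and $\gamma=\gamma_1\gamma_2^{-1}$. Matrix multiplication gives
\begin{align*}
\frac ac&=\frac{a_1}{c_1}+\frac{c_2}{cc_1}=\frac{a_1}{c_1}+\frac{\rho}{Y_1}\,\frac{\mu y}{1-\rho xy},\\
\frac dc&=-\frac{b_2}{d_2}+\frac{d_1}{cd_2}=-\frac{b_2}{d_2}+\frac{\rho}{Y_2}\,\frac{\nu x}{1-\rho xy}.
\end{align*}
For the multiplier, put $z=gi$. Then $J(\gamma,\gamma_2z)=J(\gamma_1,z)/J(\gamma_2,z)$, and
\[
\arg(c\,\gamma_2z+d)=\arg\frac{c_1i+d_1}{c_2i+d_2}=\arg(x+i)-\arg(1+i\rho y).
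\]
So $\chi(\gamma)$ is a function of $\gamma_1$ times a function of $\gamma_2$. Altogether
\begin{equation}\label{eq:B}
\mathcal B(g)=\sum_{\substack{(x,\mu)\in\mathcal P_1,\ (y,\nu)\in\mathcal P_2\\ X/2<c\le X}}\theta_1(x,\mu)\,\theta_2(y,\nu)\,e(\Phi),\qquad|\theta_1|=|\theta_2|=1,
\end{equation}
where $\Phi$ is the phase \eqref{eq:phase} with $w=y$ and
\[
A_1=m\rho/Y_1,\qquad A_2=n\rho/Y_2,\qquad A_3=-t/(2\pi).
\]
By the choice of $Y_1$ and $Y_2$ we have $T\ge\max|A_i|\ge T\rho/(4N^2)\ge T^{0.99}$. Each $\mathcal P_i$ is contained in a set as in Lemma \ref{lem:spacing}, with $Y=Y_i$. We take $h_0=I$ for the first, and $h_0=\left(\begin{smallmatrix}0&\rho^{-1/2}\\\rho^{1/2}&0\end{smallmatrix}\right)$ for the second.

Put $L=\lceil\eta^{-1/7}\rceil$, so that $L^2\le1/\rho\le N$. By the lemma, the pairs containing a heavy point contribute $O(Y_1Y_2/L)$ to $\int\mathcal B$.

For the light pairs, cut the ranges of $\mu$ and $\nu$ into intervals of length $L^{-2}$. On a pair of intervals, $c$ varies by a factor $1+O(L^{-2})$, by \eqref{eq:c}. So for each $\nu$-interval there are only $O(1)$ $\mu$-intervals on which the condition $X/2<c\le X$ is neither always true nor always false. Each $\mu$-interval contains $O(Y_1/L)$ light points, so these pairs also contribute $O(Y_1Y_2/L)$.

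There remain at most $L^4$ pairs of intervals on which the condition always holds. On each of them Proposition \ref{prop:bilinear} bounds the sum by $O(L^2Y_1Y_2\eta)$. Hence
\[
W\mathcal S\ll Y_1Y_2\big(L^{-1}+L^6\eta\big)\ll\rho X^2\eta^{1/7},
\]
which is \eqref{eq:dyadic}.
\end{proof}

\section{Growth of $Z_{m,n}(s)$}\label{sec:growth}

In this section implied constants may depend on $\Gamma$ and $\kappa$. To pass from partial sums to the zeta function we need a crude bound, polynomial in $T$ and valid for all signs of $m$ and $n$. It comes from the resolvent argument of \cite{Sel,GS}. We use the estimate \cite[Lemma 2.10]{Iwa}
\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma_\infty\backslash\Gamma:\Im\gamma z>Y\}\ll1+1/Y,
\end{equation}
which is uniform in $z\in\HH$.

\begin{lemma}\label{lem:crude}
The function $Z_{m,n}(s)$ continues holomorphically to the region $\frac23\le\sigma\le2$, $|t|\ge1$, and is $O(T^6)$ there.
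\end{lemma}

\begin{proof}
Fix a smooth function $\psi$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. For $\sigma>1$ put
\[
p(z)=\psi(y)y^se(mx),\qquad P(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}J(\gamma,z)^{-1}p(\gamma z).
\]
This is a bounded function of $z$, by \eqref{eq:count}. The Laplacian $\Delta=y^2(\partial_x^2+\partial_y^2)-i\kappa y\partial_x$ is essentially self-adjoint on forms of weight $\kappa$ and multiplier $\chi$; see \cite{Roe}.

For $\frac12\le\sigma\le2$, the function $(\Delta+s(1-s))p$ is $O(T^2y^{\sigma+1})$ and vanishes for $y\ge2$. By \eqref{eq:count} its Poincar\'e series $P^*$ is holomorphic in $s$ in this strip, and is $O(T^2)$. So the identity $P=(\Delta+s(1-s))^{-1}P^*$ continues $P$ to our region. Since $|\Im s(1-s)|\ge\frac13$ there, we have $\|P\|_2\ll T^2$.

For $\sigma>1$ and $y\le1$, the double coset decomposition gives
\[
\int_0^1P(x+iy,s)e(-nx)\,dx=\delta_{m,n}y^s+y^{1-s}\sum_{c>0}\frac{S(m,n,c)}{c^{2s}}I_c(y),
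\]
where
\[
I_c(y)=\int_\R\psi\Big(\frac1{c^2y(1+u^2)}\Big)e\Big(\frac{-mu}{c^2y(1+u^2)}\Big)\frac{e^{-i\kappa\arg(u+i)}e(-nyu)}{(1+u^2)^s}\,du.
\]
Let $I(y)$ be the same integral without its first two factors. Throughout our region,
\[
I_c(y)=I(y)+O\big(T/(c^2y)\big),\qquad I(y)=I(0)+O\big((Ty)^{1/4}\big).
\]
By Cauchy's beta integral and Stirling's formula,
\[
|I(0)|=\Big|\frac{\pi\,2^{2-2s}\,\Gamma(2s-1)}{\Gamma(s+\frac\kappa2)\Gamma(s-\frac\kappa2)}\Big|\gg|t|^{-1/2}.
\]

Let $Y\le\frac12$. Multiply the Fourier coefficient by $y^{s-2}$ and integrate over $Y\le y\le2Y$. We find
\[
Z_{m,n}(s)\int_Y^{2Y}I(y)\frac{dy}y=\int_Y^{2Y}\!\!\int_0^1P(z,s)e(-nx)y^{s-2}\,dx\,dy+E(s),
\]
where $E(s)$ is holomorphic in our region and is $O(T/Y)$. The rectangle of integration has hyperbolic area $O(1/Y)$, and by \eqref{eq:count} it covers each point of $\Gamma\backslash\HH$ at most $O(1/Y)$ times. The double integral is therefore $O(\|P\|_2/Y)$.

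If $Y\le\vep_0T^{-3}$ with $\vep_0$ small, the integral on the left is $\gg T^{-1/2}$. This gives the continuation, and taking $Y=\vep_0T^{-3}$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
The hypothesis implies $|t|\ge1$, so by Lemma \ref{lem:crude} we may assume that $T$ is large. Put $X_0=T^{36}$ and
\[
V(\xi)=\frac1{2\pi i}\int_{(1)}\xi^{-2u}e^{u^2}\frac{du}u=\frac1{\sqrt\pi}\int_{\log\xi}^\infty e^{-x^2}dx.
\]
Then
\[
\sum_{c>0}\frac{S(m,n,c)}{c^{2s}}V\Big(\frac c{X_0}\Big)=\frac1{2\pi i}\int_{(1)}Z_{m,n}(s+u)X_0^{2u}e^{u^2}\frac{du}u.
\]
Move the part $|\Im u|\le|t|/2$ of the contour to $\Re u=-\frac1{12}$. By the lemma, the right side equals
\[
Z_{m,n}(s)+O\big(T^6X_0^{-1/6}+T^6X_0^2e^{-t^2/4}\big)=Z_{m,n}(s)+O(1).
\]

On the left, the terms with $c>X_0^2$ contribute $O(1)$, since $V(\xi)\ll\xi^{-2}$. Split the others into dyadic ranges, and apply partial summation and Theorem \ref{thm:sums}. These ranges have $\log c\ll\log T$, so the first term of $\mathcal E$ may be absorbed into the second at the cost of decreasing $\delta$. For an absolute $\delta'>0$ we get
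\[
Z_{m,n}(s)\ll\sum_{j\ge0}\exp\Big(2(1-\sigma)j-\frac{2\delta'j^3}{(\log T)^2}\Big).
\]
Finally, $2(1-\sigma)j-\delta'j^3/(\log T)^2\le B(1-\sigma)^{3/2}\log T$ for all $j\ge0$ and a suitable absolute $B$, while $\sum_j\exp(-\delta'j^3/(\log T)^2)\ll(\log T)^{2/3}$.
\end{proof}

\section{Sums of Sali\'e Sums}\label{sec:salie}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Put $n=0$. Choose $k$, reduce to a dyadic sum $\mathcal S$ over $X/2<c(\gamma)\le X$, and define $Y_1=N^2$ and $Y_2$, all as in Section \ref{sec:factor}. We keep the conditions on $\gamma_1\in U\backslash\Gamma$. We now let $\gamma_2$ run over the elements of $\Gamma$ with
\[
(\gamma_2g)^{-1}z=-\frac1{\rho w},\qquad w=y+\frac{i\nu}{Y_2},\quad y\in[0,1),\quad\nu\in[\tfrac12,1).
\]
For $\gamma=\gamma_1\gamma_2^{-1}$ we have
\begin{equation}\label{eq:point}
\gamma z=\frac{a_1}{c_1}+\frac\rho{Y_1}\,\frac{\mu w}{1-\rho xw},\qquad c(\gamma)=\frac{X|1-\rho xw|}{4\sqrt{\mu\nu}}.
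\end{equation}
As before, the condition on $\mu$ is automatic when $X/2<c(\gamma)\le X$.

Let $\mathcal B(g)$ be the sum of $e(m\Re\gamma z)c(\gamma)^{-it}$ over such pairs $\gamma_1,\gamma_2$. Unfolding shows that $\int_{\Gamma\backslash G}\mathcal B$ counts each $\gamma\in U\backslash\Gamma$ with a weight. The weight is the measure of the set of $h=\gamma_1g\in G$ with positive lower left entry for which $h^{-1}\infty=-x$ and $h^{-1}\gamma z=-1/(\rho w)$ lie in the prescribed ranges.

The group $G/\{\pm I\}$ acts simply transitively on $\partial\HH\times\HH$. The invariant measure there is the Poisson kernel times $dx$ times hyperbolic area. So the weight is independent of $\gamma$, and is a constant multiple of
\[
\iiint\frac{\rho\Im w}{|1-\rho xw|^2}\,dx\,\frac{dy\,d\Im w}{(\Im w)^2}\asymp\rho.
\]

By \eqref{eq:point}, the sum $\mathcal B(g)$ has the form \eqref{eq:B}, with $A_1=m\rho/Y_1$, $A_2=0$, $A_3=-t/(2\pi)$ and $0<\Im w\le1/N$. The points $w$ belong to an isometric image of the orbit $\Gamma z$. They are therefore uniformly separated in $\HH$, and each occurs $O(1)$ times. Consequently $O(|I|Y_2)$ of them have real part in a given interval $I$ of length at least $1/N$.

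Since $A_2=0$, the phase $\Phi$ does not involve the last coordinate of the second node. We may thus spread the weight of each $w$ evenly over the nodes $(w,j/N)$ with $0\le j<N$. After division by a constant times $Y_2$ this gives a regular measure, for every $g$. The argument following \eqref{eq:B} now applies, with no heavy points on the second side, and gives $\mathcal S\ll X^2\eta^{1/7}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:salie}]
To a pair $(b,c)$ with $b^2\equiv-D\bmod c$ attach the point $(b+i\sqrt D)/c$. It is the root in $\HH$ of the positive definite integral form $[c,-2b,(b^2+D)/c]$, of discriminant $-4D$. These points make up finitely many $\SL(2,\Z)$-orbits, and reducing $b$ modulo $c$ amounts to taking the quotient by $U$. Theorem \ref{thm:orbit}, with $t=0$, $m=h$ and $(X/\sqrt D)^{1/2}$ in place of $X$, gives the first bound after decreasing $\delta$.

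The parity of $c$ is preserved by $\Gamma_0(2)$. Applying the theorem to that group shows that the same bound holds with $c$ restricted to odd values. For odd $c$, Sali\'e's evaluation \cite[Lemma 12.4]{IK} reads
\[
\frac1{\epsilon_c\sqrt c}\sum_{d\bmod c}\Big(\frac dc\Big)e\Big(\frac{d-D\ell^2\overline d}c\Big)=\sum_{y^2\equiv-D\ell^2\bmod c}e\Big(\frac{2y}c\Big).
\]
The prime $\ell$ is coprime to every $c\le X$, so we may substitute $y=\ell b$ and take $h=2\ell$. Since $\ell>X$, the second term of $\mathcal E$ dominates.
\end{proof}

\end{document}
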